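\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\begin{document}

\title{Failure of Pointwise Power Bounds at an Isolated Singularity for Supercritical Lane--Emden Equations and Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Positive solutions of $-\Delta u=u^p$ in $B_1(0)\setminus\{0\}\subset\R^n$ are $O(|x|^{-2/(p-1)})$ at the origin when $1<p\le\frac{n+2}{n-2}$. We show that this estimate does not extend to all supercritical exponents. If $n\ge12$ and $p$ exceeds the Joseph--Lundgren exponent of dimension $n-1$, then there are positive solutions whose only singularity is the origin and which exceed any prescribed power of $1/|x|$. We find their exact asymptotics. These solutions are stable, and among stable solutions the exponent cannot be lowered. We prove the corresponding blow-up result for the system $-\Delta u=v^\lambda$, $-\Delta v=u^\sigma$, and we construct unbounded solutions of the equation in exterior domains. Finally, for all $n\ge4$ and $p>\frac{n+1}{n-3}$, the equation $-\Delta u=K(x)u^p$ has arbitrarily large solutions for suitable $C^\infty$ coefficients $K$ as close to $1$ as we please.
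\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the size, near the origin, of positive solutions of the Lane--Emden system
\begin{equation}\label{sys}
\begin{aligned}-\Delta u&=v^\lambda\\ -\Delta v&=u^\sigma\end{aligned}
\qquad\text{in }B_1(0)\setminus\{0\}\subset\R^n,\ n\ge3,
\end{equation}
where $\lambda\ge\sigma\ge1$ and $\lambda\sigma>1$, and of the Lane--Emden equation
\begin{equation}\label{eq}
-\Delta u=u^p,
\end{equation}
which is the case $u=v$, $\lambda=\sigma=p$. The scaling exponents of \eqref{sys} are
\[
\alpha=\frac{2(\lambda+1)}{\lambda\sigma-1},\qquad \beta=\frac{2(\sigma+1)}{\lambda\sigma-1}.
\]
For \eqref{eq} both are equal to $2/(p-1)$.

Ghergu, Taliaferro and Verbitsky \cite{GTV} asked when all positive solutions of the inequalities $0\le-\Delta u\le v^\lambda$, $0\le-\Delta v\le u^\sigma$ obey a pointwise bound at the origin. They proved that they do if $\alpha>n-2$ and that they do not if $\alpha<n-2$. Their large solutions are harmonic outside a sequence of small balls, and so are far from solving \eqref{sys}. For the equations themselves the problem reads as follows.

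\medskip\noindent{\bf Question 1.} Does every $C^2$ positive solution of \eqref{sys} satisfy
\begin{equation}\label{typeI}
u(x)=O(|x|^{-\alpha}),\qquad v(x)=O(|x|^{-\beta})\qquad\text{as }x\to0\,?
\end{equation}
If not, is there at least some power of $1/|x|$ which bounds all solutions?
\medskip

For \eqref{eq} the estimate \eqref{typeI} was proved by Gidas and Spruck \cite{GS} for $p<\frac{n+2}{n-2}$, and by Caffarelli, Gidas and Spruck \cite{CGS} for $p=\frac{n+2}{n-2}$. For \eqref{sys}, Pol\'a\v cik, Quittner and Souplet \cite{PQS} reduced it to a Liouville theorem. Below the Sobolev hyperbola $\alpha+\beta=n-2$ that theorem is due to Souplet \cite{S} for $n=4$, and a proof in all dimensions is given in the recent preprint \cite{OAI}. Singular solutions on the hyperbola are studied in \cite{HJZZ}.

Much less is known in the supercritical range. Bidaut-V\'eron and V\'eron \cite{BVV} described the singularities of \eqref{eq} for $p>\frac{n+2}{n-2}$ under the \emph{hypothesis} \eqref{typeI}. Dancer, Guo and Wei \cite{DGW} found infinitely many nonradial singular solutions in a range of $p>\frac{n+1}{n-3}$, but these are homogeneous and satisfy \eqref{typeI}. To our knowledge, no positive solution of \eqref{sys} or \eqref{eq} violating \eqref{typeI} was known for any exponents.

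We show that the answer to both parts of Question 1 is negative when $(\lambda,\sigma)$ lies above the Joseph--Lundgren curve of dimension $n-1$ (Theorem \ref{thmsys}). For example, for each integer $m\ge3$ the equation $-\Delta u=u^7$ has a positive solution in $B_1(0)\setminus\{0\}\subset\R^{12}$ with
\begin{equation}\label{example}
\max_{|x|=\rho}u(x)\sim c\,\rho^{-m/6}\qquad\text{as }\rho\to0,
\end{equation}
whereas the rate in \eqref{typeI} is $\rho^{-1/3}$.

There is a companion question at infinity.

\medskip\noindent{\bf Question 2.} Is every $C^2$ positive solution of \eqref{eq} in the exterior of a ball bounded, or at least bounded by a fixed power of $|x|$, as $|x|\to\infty$?
\medskip

The answer is again negative (Theorem \ref{thmeq}). For stable solutions our exponent is the exact threshold in both questions (Theorem \ref{thmstable}). If a smooth coefficient is allowed in \eqref{eq}, then no pointwise bound of any kind survives, already for $n\ge4$ and $p>\frac{n+1}{n-3}$ (Theorem \ref{thmK}).

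We start from the solution of \eqref{sys} which is singular along a line. We remove the singularity at every point of the line except the origin, by inserting a regular $(n-1)$-dimensional solution whose width tends to zero at the origin. The width is dictated by a solution of the linearized system which vanishes there to high order.

The idea of this ansatz comes from minimal surface theory. Sz\'ekelyhidi \cite{Sz} used it to construct isolated singularities with cylindrical tangent cones. Related mechanisms produce type II blow-up for the heat equation \cite{HV,CMR}. Theorem \ref{thmK} is modelled on Simon's construction \cite{Si} of singular minimal hypersurfaces in smoothly perturbed metrics. For the system, the linearized operator is not self-adjoint. We invert it using positive supersolutions and the spectral theory of a compact dilation operator.

Sections \ref{sec2} and \ref{sec3} contain the statements. Section \ref{sec4} treats the linearization at the singular solution, and Section \ref{sec5} supplies the remaining ingredients of the construction. The theorems are proved in Sections \ref{sec6} and \ref{sec7}.

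\section{Statement of results for the system}\label{sec2}

We write $x=(y,z)\in\R\times\R^{n-1}$ and
\[
r=|z|,\qquad \rho=|x|,\qquad Q(t)=t(n-3-t).
\]
Thus $-\Delta r^{-t}=Q(t)r^{-t-2}$. Our hypothesis on the exponents is
\begin{equation}\label{JL}
\alpha+\beta<n-3\quad\text{and}\quad
\left[\frac{(n-3)^2-(\alpha-\beta)^2}{4}\right]^2>\lambda\sigma\,Q(\alpha)Q(\beta).
\end{equation}
It says that $(\lambda,\sigma)$ lies strictly above the Joseph--Lundgren curve of Chen, Dupaigne and Ghergu \cite{CDG}, taken in dimension $n-1$. For every $n\ge12$ it holds on a nonempty open set of exponents.

Let $t_*=(n-3-\alpha-\beta)/2$. The function $Q(\alpha+t)Q(\beta+t)$ is strictly log-concave on $(-\beta,n-3-\alpha)$ and symmetric about $t_*$, so it increases on $[0,t_*]$. Its value at $t_*$ is the left side of the second inequality in \eqref{JL}. Hence there is exactly one $\mu\in(0,t_*)$ with
\begin{equation}\label{mu}
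Q(\alpha+\mu)Q(\beta+\mu)=\lambda\sigma\,Q(\alpha)Q(\beta).
\end{equation}

Our main result is the following.

\begin{thm}\label{thmsys}
Suppose $\lambda\ge\sigma\ge1$, $\lambda\sigma>1$, and \eqref{JL} holds. Let $m>\mu/2$ be an integer. Then there exist $C^\infty$ positive solutions $u(x)$ and $v(x)$ of \eqref{sys} such that, as $x\to0$,
\begin{equation}\label{asym}
u(x)=\frac{1+O(|x|^\gamma)}{\ell^{\alpha}}\,U\Big(\frac z\ell\Big),\qquad
v(x)=\frac{1+O(|x|^\gamma)}{\ell^{\beta}}\,V\Big(\frac z\ell\Big),\qquad \ell=c|x|^{2m/\mu}.
\end{equation}
Here $c,\gamma>0$ are constants and $(U,V)$ is a bounded positive radial solution of the Lane--Emden system in $\R^{n-1}$. If $\lambda=\sigma$, we can take $u=v$.
\end{thm}

Since $m$ can be as large as we like, Question 1 has a negative answer.

\begin{cor}
The solutions in Theorem \ref{thmsys} satisfy
\[
\max_{|x|=\rho}u\sim c_1\rho^{-2m\alpha/\mu},\qquad \max_{|x|=\rho}v\sim c_2\rho^{-2m\beta/\mu}\qquad\text{as }\rho\to0,
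\]
with $c_1,c_2>0$. In particular, for every $k>0$ there is a positive solution of \eqref{sys} with $u(x)\ne O(|x|^{-k})$ and $v(x)\ne O(|x|^{-k})$ as $x\to0$.
\end{cor}

\section{Statement of results for the equation}\label{sec3}

In this section $\alpha=2/(p-1)$. The Joseph--Lundgren exponent \cite{JL} of dimension $d$ is
\[
p_{JL}(d)=1+\frac4{d-4-2\sqrt{d-1}}\quad\text{if }d\ge11,\qquad p_{JL}(d)=\infty\quad\text{if }d\le10 .
\]
For $\lambda=\sigma=p$, condition \eqref{JL} means $p>p_{JL}(n-1)$, and \eqref{mu} reads $Q(\alpha+\mu)=pQ(\alpha)$. If $n=12$ and $p=7$ then $\mu=4$, which gives \eqref{example}.

A solution of \eqref{eq} is \emph{stable} in $\Omega$ if $p\int u^{p-1}\psi^2\le\int|\nabla\psi|^2$ for all $\psi\in C_c^1(\Omega)$. The next theorem shows that neither stability nor finite energy restores the bound, and it answers Question 2.

\begin{thm}\label{thmeq}
Suppose $n\ge12$ and $p>p_{JL}(n-1)$, and let $m>\mu/2$ be an integer.
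\begin{enumerate}
\item[(i)] Equation \eqref{eq} has a stable $C^\infty$ positive solution in $B_1(0)\setminus\{0\}$ which belongs to $H^1\cap L^{p+1}(B_1(0))$ and satisfies, for some $c>0$,
\[
\max_{|x|=\rho}u\sim c\,\rho^{-2m\alpha/\mu}\qquad\text{as }\rho\to0.
\]
\item[(ii)] Equation \eqref{eq} has a stable $C^\infty$ positive solution in $\R^n\setminus\overline{B_1(0)}$ which satisfies, for some $c>0$,
\[
\max_{|x|=\rho}u\sim c\,\rho^{(2m+n-2-2\alpha-2\mu)\alpha/\mu}\qquad\text{as }\rho\to\infty.
\]
\end{enumerate}
\end{thm}

The exponent $p_{JL}(n-1)$ in Theorem \ref{thmeq} is optimal, as the following theorem shows. Its proof is a standard use of the methods of Farina \cite{F} and Wang \cite{W}, and is included only to establish sharpness.

\begin{thm}\label{thmstable}
Suppose $n\ge3$ and $\frac{n+2}{n-2}<p<p_{JL}(n-1)$. If $u$ is a stable $C^2$ positive solution of \eqref{eq} in a punctured neighborhood of the origin (resp.\ outside a ball), then $u(x)=O(|x|^{-\alpha})$ as $x\to0$ (resp.\ as $|x|\to\infty$).
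\end{thm}

Our last result gives arbitrarily large solutions in the sense of \cite{GTV}. It may be compared with the theorem of Taliaferro and Zhang \cite{TZ}, where $p=\frac{n+2}{n-2}$, $n\ge6$, and the coefficient is $C^1$.

\begin{thm}\label{thmK}
Suppose $n\ge4$ and $p>\frac{n+1}{n-3}$. Let $h:(0,1)\to(0,\infty)$ be continuous, and let $k_0\in\mathbb N$ and $\eps_0>0$. Then there exist $K\in C^\infty(\overline{B_1(0)})$ and a $C^\infty$ positive solution of
\[
-\Delta u=K(x)u^p\qquad\text{in }B_1(0)\setminus\{0\}
\]
such that $\|K-1\|_{C^{k_0}}<\eps_0$, $K-1$ vanishes to infinite order at $0$, and $u(x)\ne O(h(|x|))$ as $x\to0$.
\end{thm}

\begin{rem}
For the equation \eqref{eq} itself we do not decide the case $p=p_{JL}(n-1)$, nor the case of unstable solutions with $\frac{n+2}{n-2}<p<p_{JL}(n-1)$. We also do not know whether a single solution of \eqref{eq} can grow faster than every power.
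\end{rem}

\section{Linear estimates at the singular solution}\label{sec4}

In Sections \ref{sec4}--\ref{sec6} we assume the hypotheses of Theorem \ref{thmsys}. Inequalities between pairs, and absolute values of pairs, are taken componentwise. For $w=(w_1,w_2)$, $b>0$ and $t\in\R$ put
\[
F(w)=\big((w_2)_+^\lambda,(w_1)_+^\sigma\big),\qquad \Lambda=\operatorname{diag}(\alpha,\beta),
\]
\[
b^{-\Lambda-t}w=(b^{-\alpha-t}w_1,\,b^{-\beta-t}w_2),\qquad |w|_b=\max\{b^\alpha|w_1|,\,b^\beta|w_2|\}.
\]
The Lane--Emden system is $-\Delta w=F(w)$. The components of $F$ are convex and nondecreasing, and $F(b^{-\Lambda}w)=b^{-\Lambda-2}F(w)$. Consequently, if $b^\Lambda w$ and $b^\Lambda\tilde w$ lie in a fixed compact subset of $(0,\infty)^2$, then
\begin{equation}\label{lip}
b^2|(F'(w)-F'(\tilde w))\varphi|_b\le C|w-\tilde w|_b\,|\varphi|_b .
\end{equation}

Let $a=(a_1,a_2)$ be the positive solution of $Q(\alpha)a_1=a_2^\lambda$, $Q(\beta)a_2=a_1^\sigma$. Then $W_*=r^{-\Lambda}a$ solves the system off the axis $\{r=0\}$. Let $L_*=-\Delta-F'(W_*)$. For a constant pair $\xi$,
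\begin{equation}\label{P}
L_*(r^{-\Lambda-t}\xi)=r^{-\Lambda-t-2}P(t)\xi,\qquad
P(t)=\begin{pmatrix}Q(\alpha+t)&-\lambda a_2^{\lambda-1}\\-\sigma a_1^{\sigma-1}&Q(\beta+t)\end{pmatrix}.
\end{equation}
We have $\det P(t)=Q(\alpha+t)Q(\beta+t)-\lambda\sigma Q(\alpha)Q(\beta)$. Hence there are \emph{positive} pairs $e$ and $e_t$ such that
\begin{equation}\label{et}
P(\mu)e=0,\qquad P(t)e_t=\mathbf 1:=(1,1)\quad\text{for }\mu<t\le t_*.
\end{equation}
We fix
\[
\delta=\min\{1,\mu,t_*-\mu\},\qquad t_j=\mu+j\delta/4\quad(j=1,2,3,4).
\]
Note that $0<\beta+t_j\le\alpha+t_j<n-3$.

\begin{rem}\label{scalar}
If $\lambda=\sigma=p$, Sections \ref{sec4}--\ref{sec6} can be read with numbers in place of pairs, with $\Lambda=\alpha$, $F(w)=w_+^p$ and $P(t)=Q(\alpha+t)-pQ(\alpha)$. The number $\mu$ is the same, \eqref{et} holds, and no argument changes. This yields solutions of \eqref{eq}.
\end{rem}

\begin{lem}\label{neumann}
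Let $\Omega\subset\R^n$ be open, with Green operator $G$ for $-\Delta$. Let $A$ be a $2\times2$ matrix of nonnegative locally bounded functions on $\Omega$. Suppose $h$ is a positive $C^2$ pair with $-\Delta h\ge Ah+|f|$ in $\Omega\setminus\{r=0\}$. Then
$\varphi=\sum_{j\ge0}(GA)^jGf$
is locally integrable, $|\varphi|\le h$, and $-\Delta\varphi-A\varphi=f$ in $\mathcal D'(\Omega)$.
\end{lem}

\begin{proof}
The axis is polar, so $h$ extends to a superharmonic pair in $\Omega$. By the Riesz decomposition, $h\ge G(Ah+|f|)$. By induction, the partial sums of $\sum(GA)^jG|f|$ are at most $h$. Thus the series converges absolutely and $\varphi=G(A\varphi+f)$.
\end{proof}

Let $\mathcal H$ be the Banach space of solutions of $L_*\varphi=0$ in $B_1(0)\setminus\{r=0\}$ for which $\|\varphi\|=\sup r^{t_2}|\varphi|_r$ is finite. The dilation $(D\varphi)(x)=2^{-\Lambda}\varphi(x/2)$ maps $\mathcal H$ into itself.

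\begin{lem}\label{compact}
The operator $D:\mathcal H\to\mathcal H$ is compact.
\end{lem}

\begin{proof}
By interior estimates away from the axis and the inequality $t_1<t_2$, it is enough to show that $\|\varphi\|\le1$ implies $|\varphi|_r\le Cr^{-t_1}$ in $B_{1/2}(0)$.

Let $|y_0|\le1/2$. On $Z=\{|y-y_0|<1/4,\ 0<r<1/4\}$ define
\[
h=C_1r^{-\Lambda-t_1}e_{t_1}+C_0(y-y_0)^2r^{-\Lambda-t_2}e_{t_2},\qquad g=r^{-\Lambda-t_3}e_{t_3}.
\]
By \eqref{P} and \eqref{et}, $L_*g>0$ and
\[
L_*h\ge C_1r^{-\Lambda-t_1-2}\mathbf 1-2C_0r^{-\Lambda-t_2}e_{t_2}.
\]
Choosing first $C_0$ and then $C_1$ large, we have $L_*h\ge0$ in $Z$ and $h\ge|\varphi|$ on $\partial Z\setminus\{r=0\}$.

Let $\eta\ge0$ be the least number for which $\psi=h+\eta g-\varphi\ge0$ in $Z$. Suppose $\eta>0$. Since $g$ dominates $\varphi$ near the axis, some component of $\psi$ vanishes at a point of $Z$. At that point the same component of $L_*\psi$ is nonpositive, because $F'(W_*)\ge0$. This contradicts $L_*\psi>0$. So $\varphi\le h$, and likewise $-\varphi\le h$. Now take $y=y_0$.
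\end{proof}

Let $\Sigma$ be the countable set of those $\tau>0$ for which $2^{-\tau}$ is the modulus of a (complex) eigenvalue of $D$. The next result solves $L_*\varphi=f$ with an arbitrarily high order of vanishing at the origin.

\begin{thm}\label{model}
Let $\tau\in(0,\infty)\setminus\Sigma$ and $\theta\in(0,1)$. Suppose $f$ vanishes where $r<\theta\rho$, and $\rho^2|f|_\rho\le\rho^\tau$ in $\R^n\setminus\{0\}$. Then there is a solution of $L_*\varphi=f$ in $\R^n\setminus\{r=0\}$, depending linearly on $f$, such that
\[
|\varphi|_r\le C\rho^\tau(\rho/r)^{t_2}.
\]
The constant $C$ is independent of $f$.
\end{thm}

\begin{proof}
Let $\Pi$ be the Riesz projection of $D$ for the eigenvalues of modulus greater than $2^{-\tau}$. It is real and of finite rank, $D$ is invertible on $\Pi\mathcal H$, and for some $\eta\in(0,\tau)$,
\begin{equation}\label{split}
\|D^j(I-\Pi)\|\le C2^{-j(\tau+\eta)},\qquad \|D^{-j}\Pi\|\le C2^{j(\tau-\eta)}\qquad(j\ge0).
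\end{equation}
Each $q\in\Pi\mathcal H$ extends to a solution of $L_*q=0$ in $\R^n\setminus\{r=0\}$. Indeed, the formulas $q(x)=2^{-j\Lambda}(D^{-j}q)(2^{-j}x)$, $|x|<2^j$, agree for different $j$. By \eqref{split},
\begin{equation}\label{qout}
|q|_r\le C\|q\|\rho^{\tau-\eta}(\rho/r)^{t_2}\qquad\text{for }\rho\ge1.
\end{equation}

Now let $|g|\le\mathbf 1$ be supported in $\{1\le\rho\le2,\ r\ge\theta\}$. Apply Lemma \ref{neumann} in $\R^n\setminus\{r=0\}$ with $A=F'(W_*)$ and $h=Cr^{-\Lambda-t_2}e_{t_2}$. It gives a solution of $L_*\varphi_g=g$ with $|\varphi_g|_r\le Cr^{-t_2}$. The restriction of $\varphi_g$ to $B_1(0)$ lies in $\mathcal H$. Put $Tg=\varphi_g-\Pi\varphi_g$, with the second term extended as above. Then $L_*Tg=g$. Using the first estimate in \eqref{split} for $\rho<1$, and \eqref{qout} for $\rho\ge1$, we get
\begin{equation}\label{Tg}
|Tg|_r\le C\rho^\tau\min\{\rho^\eta,\rho^{-\eta}\}(\rho/r)^{t_2}.
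\end{equation}

For $j\in\mathbb Z$ let $g_j(x)=2^{-j\tau}2^{j(\Lambda+2)}f(2^jx)$ if $1\le|x|<2$, and $g_j(x)=0$ otherwise. The $g_j$ are uniformly bounded. By \eqref{Tg}, the series
\[
\varphi(x)=\sum_{j\in\mathbb Z}2^{j\tau}2^{-j\Lambda}(Tg_j)(2^{-j}x)
\]
converges locally uniformly off the axis and satisfies the stated bound. It solves $L_*\varphi=f$.
\end{proof}

\section{Preliminary lemmas}\label{sec5}

We first construct the regular profile. Radial solutions lying below $W_*$ were obtained in \cite{CDG}, and their expansion in the scalar case is in \cite{GNW}. We need the expansion for the system, and derive it by the monotone iteration used for travelling fronts in \cite{D}.

\begin{lem}\label{profile}
There is a $C^\infty$ radial solution $W=(U,V)$ of $-\Delta W=F(W)$ in $\R^{n-1}$ such that $0<W\le W_*$ and
\begin{equation}\label{exp}
W=W_*-r^{-\Lambda-\mu}e+Y,\qquad |Y|_r+r|Y'|_r+r^2|Y''|_r\le Cr^{-t_4}\quad\text{for }r\ge1.
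\end{equation}
\end{lem}

\begin{proof}
Let $N$ be the Newtonian potential operator $(-\Delta)^{-1}$ of $\R^{n-1}$, and let $J_0=r^{-\Lambda-\mu}e$. Then $NF(W_*)=W_*$ and $NF'(W_*)J_0=J_0$. Define
\[
W^0=(W_*-J_0)_+,\qquad W^{j+1}=NF(W^j).
\]
By convexity, $F(W^0)\ge F(W_*)-F'(W_*)J_0$, so $W^1\ge W^0$. Hence $W^j$ increases to a solution of $W=NF(W)$ with $0<W\le W_*$. Moreover $r^\Lambda W^j$ is nondecreasing in $r$. This is clear for $j=0$, and it is preserved because $NF$ is monotone and commutes with scaling.

The pairs $Y^j=W^j-W_*+J_0\ge0$ satisfy
\[
Y^{j+1}=NF'(W_*)Y^j+N\big[F(W^j)-F(W_*)-F'(W_*)(W^j-W_*)\big].
\]
Since $|W^j-W_*|_r\le C\min\{1,r^{-\mu}\}$ and $t_4\le2\mu$, the bracket is at most $C_0r^{-\Lambda-t_4-2}\mathbf 1$. Choose $C_1\ge C_0$ such that $Y^0\le C_1r^{-\Lambda-t_4}e_{t_4}$. By \eqref{et} and induction, the same bound holds for every $Y^j$. This proves the estimate for $Y$ in \eqref{exp}. The estimates for $Y'$ and $Y''$ then follow from the radial equation.

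It remains to show that $W$ is bounded. As $r\to0$, $r^\Lambda W$ decreases to a limit $b$, and $b\ne a$ by \eqref{exp}. Passing to the limit in the rescaled integral equation gives $Q(\alpha)b_1=b_2^\lambda$ and $Q(\beta)b_2=b_1^\sigma$. Thus $b=0$.

So $M=\max\{U^{1/\alpha},V^{1/\beta}\}$ satisfies $rM\to0$. Also $V^\lambda\le M^{\alpha+2}$ and $U^\sigma\le M^{\beta+2}$. Fix $0<\vartheta<2/(\alpha+2)$. Given $\eta>0$, choose $r_0$ with $rM\le\eta$ on $(0,r_0)$. For $\eps>0$ let
\[
S=\sup_{0<r<r_0}\frac{M}{r^{-\vartheta}+\eps r^{-1}}<\infty .
\]
The integral equation gives, for $r<r_0$,
\[
U\le C(r_0)+C\eta^2S^\alpha(r^{-\vartheta}+\eps r^{-1})^\alpha,
\]
and the same for $V$ with $\beta$ in place of $\alpha$. If $\eta$ is small, it follows that $S\le C'(r_0)+S/2$, uniformly in $\eps$. Therefore $M=O(r^{-\vartheta})$. Then $F(W)=O(r^{-\vartheta(\alpha+2)})$ with $\vartheta(\alpha+2)<2$, so $W$ is bounded. Being positive, it is smooth.
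\end{proof}

From now on we use the notation
\begin{equation}\label{scales}
\kappa=\frac{2m}\mu>1,\qquad \ell=\rho^\kappa,\qquad \eps=\frac\ell\rho,\qquad s=(r^2+\ell^2)^{1/2},\qquad W_\ell=\ell^{-\Lambda}W\Big(\frac z\ell\Big).
\end{equation}
All of these except $\kappa$ are functions of $x$. We work in $B_R(0)\setminus\{0\}$ with $R$ small, so that $\eps$ is small and $s\le2\rho$. Constants will not depend on $R$. By Lemma \ref{profile}, $s^\Lambda W_\ell$ stays in a compact subset of $(0,\infty)^2$, and
\begin{equation}\label{close}
0\le F'(W_\ell)\le F'(W_*),\qquad |W_\ell-W_*|_r\le C(\ell/r)^\mu.
\end{equation}
We let $\chi$ be a smooth function of $r/\ell$ which is $0$ for $r\le\ell$ and $1$ for $r\ge2\ell$.

\begin{lem}\label{jacobi}
There exist $k\ge0$ and a smooth solution $J$ of $L_*J=0$ in $\R^n\setminus\{r=0\}$ such that $\tilde J=J-\ell^\mu r^{-\Lambda-\mu}e$ satisfies
\begin{equation}\label{Jt}
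|\tilde J|_r+r|\nabla\tilde J|_r+r^2|\nabla^2\tilde J|_r\le C\Big(\frac\ell r\Big)^\mu\Big(\frac r\rho\Big)^2|\log\rho|^k
\qquad\text{for }r\ge\ell,\ \rho<\tfrac12.
\end{equation}
\end{lem}

\begin{proof}
Take
\[
J=r^{-\Lambda-\mu}\sum_{j=0}^my^{2m-2j}r^{2j}c_j(\log r),
\]
where $c_0=e$ and the $c_j$ are pairs of polynomials. By \eqref{P}, $L_*J=0$ provided
\[
P(\mu-2j-\partial)c_j=(2m-2j+2)(2m-2j+1)c_{j-1}\qquad(1\le j\le m),
\]
where $\partial$ is differentiation with respect to $\log r$. A nonzero scalar differential operator with constant coefficients maps polynomials onto polynomials. Since $\det P\not\equiv0$, Cramer's rule gives polynomial solutions $c_j$.

Finally, $\ell^\mu=\rho^{2m}$, the polynomial $y^{2m}-\rho^{2m}$ is divisible by $r^2$, and $|\log r|\le\kappa|\log\rho|$ for $\ell\le r\le\rho$. This gives \eqref{Jt}.
\end{proof}

Since $\Sigma$ is countable, we can fix $\nu\in(0,\delta/4)$ such that $\tau=(\kappa-1)(t_3+\nu)\notin\Sigma$. Define
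\begin{equation}\label{weight}
\omega=\eps^\nu(\ell/s)^{t_3}=\rho^\tau(\rho/s)^{t_3},\qquad
\|\varphi\|_X=\sup\frac{|\varphi|_s}\omega,\qquad \|f\|_{X'}=\sup\frac{s^2|f|_s}\omega .
\end{equation}
The suprema are essential suprema over $B_R(0)\setminus\{0\}$, and $X$, $X'$ denote the corresponding Banach spaces.

\begin{lem}\label{inverse}
Let $L=-\Delta-F'(W_\ell)$. For all small $R$ there is a linear operator $\mathcal S:X'\to X$, bounded uniformly in $R$, such that $L\mathcal Sf=f$ in $\mathcal D'(B_R(0)\setminus\{0\})$.
\end{lem}

\begin{proof}
Let $\|f\|_{X'}\le1$, and extend $f$ by zero.

\emph{Step I. Solving near the axis.} Let $h=\rho^{\tau+t_3}r^{-\Lambda-t_3}e_{t_3}$. Then
\[
L_*h=\rho^{\tau+t_3}r^{-\Lambda-t_3-2}\big(\mathbf 1+O(r^2/\rho^2)\big).
\]
Fix $\theta>0$ so small that the last factor is at least $\frac12\mathbf 1$ for $r<4\theta\rho$. By \eqref{close}, $2Lh\ge2L_*h\ge|f|$ there. Lemma \ref{neumann} gives a solution of $L\varphi_1=f$ in $\{r<4\theta\rho\}\cap B_{2R}(0)$ with $|\varphi_1|\le2h$.

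Thus $|\varphi_1|_s\le C\omega$ where $r\ge\ell$. If $r(x)<\ell(x)$ and $|x|<R$, consider the pair $\ell(x)^\Lambda\varphi_1(x+\ell(x)\,\cdot)$ on the unit ball. It solves a linear system with bounded coefficients and with right side $O(\omega(x))$. Its $L^1$ norm is $O(\omega(x))$, because $\alpha+t_3<n-1$. Interior estimates give $|\varphi_1|_s\le C\omega$ at $x$ too. They also give $\rho|\nabla\varphi_1|_\rho\le C\rho^\tau$ where $\theta\rho\le r\le2\theta\rho$ and $\rho<R$.

Let $\psi$ be a smooth function of $r/\rho$ which is $1$ for $r\le\theta\rho$ and $0$ for $r\ge2\theta\rho$. In $B_R(0)\setminus\{0\}$ we have
\[
L(\psi\varphi_1)=f-\tilde f,\qquad \tilde f=(1-\psi)f+2\nabla\psi\cdot\nabla\varphi_1+\varphi_1\Delta\psi.
\]
Here $\tilde f=0$ for $r<\theta\rho$, and $\rho^2|\tilde f|_\rho\le C\rho^\tau$. Extend $\tilde f$ by zero outside $B_R(0)$.

\emph{Step II. Solving away from the axis.} By Theorem \ref{model} there is $\varphi_2$ with $L_*\varphi_2=\tilde f$. That theorem and interior estimates give
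\[
|\varphi_2|_r+r|\nabla\varphi_2|_r\le C\rho^\tau(\rho/r)^{t_2}.
\]
So $\|\chi\varphi_2\|_X\le C$. For small $R$ we have $\chi\tilde f=\tilde f$, and therefore
\[
L(\chi\varphi_2)=\tilde f+Tf,\qquad Tf:=\chi\big(F'(W_*)-F'(W_\ell)\big)\varphi_2-2\nabla\chi\cdot\nabla\varphi_2-\varphi_2\Delta\chi .
\]
By \eqref{lip}, \eqref{close} and $t_3-t_2=\delta/4\le\mu$,
\[
s^2|Tf|_s\le C\Big(\frac\ell s\Big)^\mu\rho^\tau\Big(\frac\rho s\Big)^{t_2}
=C\omega\Big(\frac\ell s\Big)^\mu\Big(\frac s\rho\Big)^{\delta/4}\le C\eps^{\delta/4}\omega .
\]

Thus $\mathcal S_0f=\psi\varphi_1+\chi\varphi_2$ defines a uniformly bounded linear operator with $L\mathcal S_0=I+T$, and $\|T\|_{X'\to X'}\le1/2$ for small $R$. Take $\mathcal S=\mathcal S_0(I+T)^{-1}$.
\end{proof}

\section{Proof of the result for the system}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thmsys}]
Our approximate solution and its error are
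\[
w_0=W_\ell-\chi\tilde J,\qquad E=-\Delta w_0-F(w_0).
\]
By \eqref{Jt} and $\nu<\delta\le\min\{\mu,2\}$,
\begin{equation}\label{w0}
|w_0-W_\ell|_s\le C\eps^\delta|\log\rho|^k\le C\eps^\nu .
\end{equation}
In particular $s^\Lambda w_0$ stays in a compact subset of $(0,\infty)^2$.

\emph{Step I. The error.} We claim that
\begin{equation}\label{err}
s^2|E|_s\le C\Big(\frac\ell s\Big)^{t_4}\Big(\frac s\rho\Big)^2|\log\rho|^{2k}.
\end{equation}
For a function $\Phi(\ell,z)$, let $\mathcal K[\Phi]$ be the difference between the Laplacian of $x\mapsto\Phi(\ell(x),z)$ and $\Delta_z\Phi$ computed with $\ell$ frozen. We have $|\nabla\ell|\le C\ell/\rho$, $|\Delta\ell|\le C\ell/\rho^2$ and $|\nabla_z\ell|\le C\ell r/\rho^2$. Hence
\begin{equation}\label{K}
|\mathcal K[\Phi]|\le C\rho^{-2}\big(|\ell\Phi_\ell|+|\ell^2\Phi_{\ell\ell}|+r|\ell\nabla_z\Phi_\ell|\big),
\end{equation}
where the subscripts on $\Phi$ denote derivatives.

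If $r\le2\ell$, write
\[
E=-\mathcal K[W_\ell]+\Delta(\chi\tilde J)+F(W_\ell)-F(W_\ell-\chi\tilde J).
\]
By \eqref{K} and \eqref{Jt}, $s^2|E|_s\le C\eps^2|\log\rho|^k$. This gives \eqref{err}, because $s\le3\ell$.

If $r\ge2\ell$, then $w_0=W_*-J+Y_\ell$, where $Y_\ell=\ell^{-\Lambda}Y(z/\ell)$. We use $L_*J=0$ and the equation for $W_\ell$ with $\ell$ frozen. They give
\[
-\Delta w_0=F(W_\ell)-F'(W_*)\tilde J-\mathcal K[Y_\ell].
\]
Hence
\[
E=\int_0^1\big(F'(W_\ell-t\tilde J)-F'(W_*)\big)\tilde J\,dt-\mathcal K[Y_\ell].
\]
By \eqref{lip}, \eqref{close} and \eqref{Jt}, the integral contributes at most $C(\ell/r)^{2\mu}(r/\rho)^2|\log\rho|^{2k}$ to $r^2|E|_r$. By \eqref{exp} and \eqref{K}, the last term contributes at most $C(\ell/r)^{t_4}(r/\rho)^2$. Since $t_4\le2\mu$, \eqref{err} is proved.

Now $(\ell/s)^{\delta/4}(s/\rho)^2\le C\eps^{\delta/4}$. So \eqref{err} gives $s^2|E|_s\le C\eps^{\delta/4-\nu}|\log\rho|^{2k}\omega$. As $\eps$ is a positive power of $\rho$,
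\begin{equation}\label{Esmall}
\|E\|_{X'}\to0\qquad\text{as }R\to0 .
\end{equation}

\emph{Step II. The fixed point.} The pair $w=w_0+\varphi$ solves $-\Delta w=F(w)$ if
\[
\varphi=\mathcal S\big(\mathcal N(\varphi)-E\big),\qquad \mathcal N(\varphi)=F(w_0+\varphi)-F(w_0)-F'(W_\ell)\varphi.
\]
If $\|\varphi\|_X\le1$, then $|\varphi|_s\le\omega\le\eps^\nu$. By \eqref{lip} and \eqref{w0}, the Lipschitz constant of $\mathcal N$, as a map from the unit ball of $X$ into $X'$, is at most $C\sup\eps^\nu$. This tends to $0$ with $R$. Also $\mathcal N(0)=0$.

By Lemma \ref{inverse} and \eqref{Esmall}, the contraction principle gives a fixed point in the unit ball of $X$ when $R$ is small. The resulting solution satisfies
\begin{equation}\label{final}
|w-W_\ell|_s\le C\eps^\nu\qquad\text{in }B_R(0)\setminus\{0\}.
\end{equation}
It is therefore positive and locally bounded in $B_R(0)\setmin\{0\}$, and hence smooth there. The rescaled pair $(R/2)^\Lambda w(Rx/2)$ solves \eqref{sys} and satisfies \eqref{asym} with $\gamma=(\kappa-1)\nu$. The last assertion of the theorem follows from Remark \ref{scalar}.
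\end{proof}

\section{Proofs of the results for the equation}\label{sec7}

\begin{proof}[Proof of Theorem \ref{thmeq}]
(i) Let $u$ be the solution just constructed, in the scalar setting of Remark \ref{scalar}. By \eqref{final}, $W_\ell\le W_*$ and \eqref{JL}, for small $R$,
\[
pu^{p-1}\le(1+C\eps^\nu)\frac{pQ(\alpha)}{r^2}\le\frac{(n-3)^2}{4r^2}.
\]
So $u$ is stable, by Hardy's inequality in the variable $z\in\R^{n-1}$. Interior estimates give $u+s|\nabla u|\le Cs^{-\alpha}$ in $B_{R/2}(0)$. Since $\alpha(p+1)=2\alpha+2<n-1$, we get $u\in H^1\cap L^{p+1}$.

(ii) In the scalar case $L_*=-\Delta-pQ(\alpha)r^{-2}$. This operator is covariant under the Kelvin transform $\varphi^*(x)=\rho^{2-n}\varphi(x/\rho^2)$, namely $L_*\varphi^*=\rho^{-4}(L_*\varphi)^*$.

Also $P(\mu-2j)\ne0$ for $j\ge1$. So the $c_j$ in Lemma \ref{jacobi} are constants, and $J$ is homogeneous of degree $2m-\alpha-\mu$. Redefine
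\[
\kappa=-\frac{2m+n-2-2\alpha-2\mu}{\mu}<0
\]
and keep the other definitions in \eqref{scales}. Then $J^*=\rho^{\kappa\mu-2m}J$. Hence $J^*$ satisfies \eqref{Jt} for large $\rho$, with $k=0$. Moreover $\eps=\rho^{\kappa-1}\to0$ as $\rho\to\infty$.

The Kelvin transform preserves $r/\rho$. It changes the exponent $\tau$ in Theorem \ref{model} into $\tau^*=-\tau-(n-2-2\alpha)$. So that theorem also holds whenever $\tau^*\in(0,\infty)\setminus\Sigma$. For $\tau=(\kappa-1)(t_3+\nu)$ we have
\[
\tau^*>(1-\kappa)\mu-(n-2-2\alpha)=2m-\mu>0,
\]
and we choose $\nu\in(0,\delta/4)$ so that $\tau^*\notin\Sigma$.

The proofs of Lemma \ref{inverse} and Theorem \ref{thmsys} use nothing else about $\kappa$ and $\tau$. They apply with $J^*$ in place of $J$, with $\{\rho>R\}$ and $\{\rho>R/2\}$ in place of the two balls, and with $R\to\infty$. We obtain a solution satisfying \eqref{final} for $\rho>R$. It is stable as in (i), and $\max_{|x|=\rho}u\sim c\rho^{-\kappa\alpha}$. Rescaling completes the proof.
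\end{proof}

\begin{proof}[Proof of Theorem \ref{thmstable}]
Let $q_*=3p-1+2\sqrt{p(p-1)}$. The condition $p<p_{JL}(n-1)$ is equivalent to $\alpha q_*>n-1$. Fix $q\in(p+1,q_*)$ with $\alpha q>n-1$. By Lemma \ref{farina}, the functions $u_R(x)=R^\alpha u(Rx)$ are bounded in $H^1\cap L^q(\{1/2<|x|<2\})$ as $R\to0$ (resp.\ $R\to\infty$).

As a function of $t=\log\rho$ and of the point on $S^{n-1}$, $w=\rho^\alpha u$ satisfies
\[
\frac d{dt}\int_{S^{n-1}}\Big(\frac{w_t^2-|\nabla_{S}w|^2-\alpha(n-2-\alpha)w^2}2+\frac{w^{p+1}}{p+1}\Big)=-(n-2-2\alpha)\int_{S^{n-1}}w_t^2 .
\]
Here $n-2-2\alpha>0$. The quantity differentiated on the left is monotone and has bounded averages over unit intervals, so it is bounded. Hence $w_t$ is square integrable on the end in question.

Suppose $|x_j|^\alpha u(x_j)\to\infty$, where $R_j=|x_j|\to0$ (resp.\ $\infty$). Along a subsequence, $u_{R_j}$ converges in $L^2$ of the annulus to some $u_\infty\in L^q$, which is homogeneous of degree $-\alpha$. By homogeneity, $\int_{B_b(\xi)}u_\infty^q\le Cb$ for $|\xi|=1$ and $b<1/2$. H\"older's inequality gives
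\[
b^{2\alpha-n}\int_{B_b(\xi)}u_\infty^2\le Cb^{2(\alpha q-n+1)/q}.
\]
Fix $b$ so that the right side is less than half the constant $\eps_1$ of Lemma \ref{epsreg}. For large $j$ that lemma applies to $b^\alpha u_{R_j}(x_j/R_j+b\,\cdot)$. So $R_j^\alpha u(x_j)\le Cb^{-\alpha}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmK}]
In this proof $W(\zeta)$ is the radial solution of $-\Delta W=W^p$ in $\R^{n-1}$ with $W(0)=1$. Since $p$ is supercritical in dimension $n-1$, $W$ is positive and $|\zeta|^\alpha W\to a:=Q(\alpha)^{1/(p-1)}$ as $|\zeta|\to\infty$ (see \cite{JL,GNW}).

In the variable $t=\log|\zeta|$, the function $|\zeta|^\alpha W$ solves an autonomous equation. Its linearization at $a$ is
\begin{equation}\label{ode}
g''+(n-3-2\alpha)g'+(p-1)Q(\alpha)g=0 .
\end{equation}
Both coefficients are positive. Fix $\gamma\in(0,1)$ such that the characteristic roots have real part less than $-\gamma$. Then $|\zeta|^\alpha W-a$ and all its $t$-derivatives are $O(|\zeta|^{-\gamma})$.

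\emph{Step I. The width.} Let $b(t)=e^{-1/(1-t^2)}$ for $|t|<1$, and $b(t)=0$ otherwise. For $0<|y|\le1$ define
\[
\ell(y)=\sum_{j\ge0}c_j\,b(2^{j+1}|y|-2)>0 .
\]
We choose $0<c_j\le2^{-j^2-2}$ so small that $\ell(2^{-j})^{-\alpha}=(c_jb(0))^{-\alpha}\ge jh(2^{-j})$ for $j\ge1$. Then $\ell\le1$, and $\ell=O(|y|^k)$ for every $k$.

For all $i\ge1$ and $\eta\in(0,1)$ we have $|b^{(i)}|\le C_{i,\eta}b^{1-\eta}$. Therefore $|\ell^{(i)}|\le C\ell^{1-\eta}\sum_jc_j^\eta2^{ij}$, and so
\begin{equation}\label{logl}
|(\log\ell)^{(i)}|\le C_{i,\eta}\,\ell^{-\eta}\qquad\text{for all }i\ge1,\ \eta>0.
\end{equation}

\emph{Step II. Function classes.} Let $s=(r^2+\ell(y)^2)^{1/2}$ and $\zeta=z/\ell$. For $m\ge0$ let $\A^m$ consist of the smooth functions on $\{0<|y|\le1,\ r\le1\}$ which are radial in $z$ and satisfy
\begin{equation}\label{class}
|\partial_y^i\nabla_z^kg|\le C_{i,k,\eta}\,\ell^{\gamma-\eta}s^{m-\gamma-k}\qquad\text{for all }i,k\ge0,\ \eta>0 .
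\end{equation}
By \eqref{logl}, we get the same class if $\partial_y$ is taken at fixed $\zeta$. The classes decrease with $m$, we have $\A^m\A^{m'}\subset\A^{m+m'}$, and the elements of $\A^2$ are bounded. Put
\[
\phi_0=\log\big(\ell^{-\alpha}W(\zeta)\big),\qquad \mathcal R(\phi)=-\Delta\phi-|\nabla\phi|^2-e^{(p-1)\phi},
\]
\[
\mathcal Lg=-\Delta_zg-2\nabla_z\phi_0\cdot\nabla_zg-(p-1)e^{(p-1)\phi_0}g .
\]
Then $u=e^\phi$ solves $-\Delta u=Ku^p$ with $K=1+e^{-(p-1)\phi}\mathcal R(\phi)$. The operator $\mathcal L$ maps $\A^{m+2}$ into $\A^m$. We need three facts.

(a) $\mathcal R(\phi_0)\in\A^0$. Indeed $\mathcal R(\phi_0)=-\partial_y^2\phi_0-(\partial_y\phi_0)^2$, and
\[
\partial_y\phi_0=-(\log\ell)'\big(\alpha+\zeta\cdot\nabla\log W(\zeta)\big)\in\A^0.
\]

(b) If $G\in\A^2$ and $g\in\A^{m+2}$, then $\mathcal R(\phi_0+G+g)-\mathcal R(\phi_0+G)-\mathcal Lg\in\A^{m+2}$. Indeed this expression equals
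\begin{multline*}
-\partial_y^2g-2\partial_y\phi_0\,\partial_yg-2\nabla G\cdot\nabla g-|\nabla g|^2\\
-e^{(p-1)\phi_0}\Big[e^{(p-1)G}\big(e^{(p-1)g}-1\big)-(p-1)g\Big].
\end{multline*}
The bracket is in $\A^{m+4}$, the factor in front of it lowers the index by $2$, and the other terms are in $\A^{m+2}$.

(c) If $f\in\A^m$, then the solution of $\mathcal Lg=f$ which is radial and regular in $z$, with $g(y,0)=0$, lies in $\A^{m+2}$. Indeed, in the variable $\zeta$ the operator $\ell^2\mathcal L$ does not depend on $y$, so its inverse commutes with $\partial_y$ at fixed $\zeta$. In the variable $t$, the coefficients of $-|\zeta|^2\ell^2\mathcal L$ converge to those of \eqref{ode}. Its evolution operator from $t'$ to $t\ge t'\ge0$ is therefore $O(e^{-\gamma(t-t')})$. By variation of constants, a right side of size $(1+|\zeta|)^{m-\gamma}$ for $\ell^2\mathcal L$ produces a solution of size $(1+|\zeta|)^{m+2-\gamma}$. The bounds for $\zeta$-derivatives follow from the equation.

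\emph{Step III. Summation.} By (a), (b) and (c) we can define $g_j\in\A^{2j}$, $j\ge1$, recursively by
\[
\mathcal Lg_j=-\mathcal R(\phi_0+g_1+\dots+g_{j-1}),\qquad g_j(y,0)=0,
\]
and then $\mathcal R(\phi_0+g_1+\dots+g_j)\in\A^{2j}$.

Let $\chi_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
g=\sum_{j\ge1}\chi_0(\ell/l_j)\,g_j ,
\]
where the numbers $l_j\downarrow0$ are chosen as follows. By \eqref{logl}, the $y$-derivatives of $\chi_0(\ell/l_j)$ are $O(\ell^{-\eta})$ for every $\eta>0$, uniformly in $l_j$. Using the estimates for $g_j$ with $\eta/2$ in place of $\eta$, we gain a factor $(2l_j)^{\eta/2}$. So we can take $l_j$ so small that the $j$th term satisfies \eqref{class} with $m=2j$, $\eta=1/j$ and constant $4^{-j}$, for all $i,k\le j$.

Each function $(1-\chi_0(\ell/l_j))g_j$ lies in every $\A^m$, because $s\ge l_j$ on its support. Hence $g-g_1-\dots-g_j\in\A^{2j+2}$ for every $j$. By (b), $\mathcal R(\phi_0+g)$ lies in every $\A^m$.

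Let $u=e^{\phi_0+g}$. Then $K-1$ lies in every $\A^m$, and so
\begin{equation}\label{flat}
|\nabla^k(K-1)|\le C_k\,\ell(y)^{\gamma/2}\qquad\text{for all }k\ge0.
\end{equation}
Thus $K$ extends smoothly to $\{y=0\}$, and $K-1$ vanishes there to infinite order. On each set $\{r\ge r_0\}$ with $r_0>0$, the function $\log(r^\alpha u/a)$ obeys the same bounds. So $u$ extends to a smooth positive solution in $B_1(0)\setminus\{0\}$.

The constants $C_k$ depend on $\ell$ only through the constants in \eqref{logl}. These remain valid when $\ell$ is multiplied by a small positive number. Doing so, we obtain $\|K-1\|_{C^{k_0}}<\eps_0$ from \eqref{flat}. Finally,
\[
u(2^{-j},0)=\ell(2^{-j})^{-\alpha}\ge jh(2^{-j}).\qedhere
\]
\end{proof}

\appendix
\section{Two facts about stable solutions}

The following is a special case of \cite[Proposition 4]{F}.

\begin{lem}\label{farina}
Let $p>1$, $p+1\le q<3p-1+2\sqrt{p(p-1)}$ and $\Omega'\Subset\Omega\subset\R^n$. Then every stable $C^2$ positive solution of \eqref{eq} in $\Omega$ satisfies
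\[
\int_{\Omega'}(|\nabla u|^2+u^q)\le C(n,p,q,\Omega',\Omega).
\]
\end{lem}

The next lemma is a form of the $\eps$-regularity theorem of \cite{W}. We recall its short proof.

\begin{lem}\label{epsreg}
There exist $\eps_1,C>0$, depending only on $n\ge3$ and $p>1$, such that every stable $C^2$ positive solution of \eqref{eq} in $B_1(0)$ with $\int_{B_1}u^2\le\eps_1$ satisfies $u(0)\le C$.
\end{lem}

\begin{proof}
Testing stability with $u\psi$, and the equation with $u\psi^2$, gives
\begin{equation}\label{cacc}
\int\big(u^{p+1}\psi^2+|\nabla(u\psi)|^2\big)\le C\int u^2|\nabla\psi|^2 .
\end{equation}
Let $I(b)$ be the mean of $u^2$ over $B_b(0)$. By \eqref{cacc}, the function $u/\sqrt{I(1)}$ is bounded in $H^1(B_{1/2})$. Its Laplacian has $L^1(B_{1/2})$ norm at most $CI(1)^{\frac p{p+1}-\frac12}$. So when $I(1)$ is small it is close in $L^2(B_{1/2})$ to a harmonic function.

Hence, for each $b\in(0,1/4)$, we have $I(b)\le C(n)I(1)$ provided $\eps_1$ is small enough. Fix $0<\eta<\min\{2\alpha,2/p\}$, and then fix $b$ with $C(n)\le b^{-\eta}$. Since $\eta<2\alpha$, the rescaled solution $b^\alpha u(bx)$ again satisfies the hypothesis. Iteration gives $I(t)\le Ct^{-\eta}$ for $0<t\le1$.

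By \eqref{cacc} and H\"older's inequality, the mean of $u^p$ over $B_t(0)$ is at most $Ct^{-(2+\eta)p/(p+1)}$ for $t\le1/2$. Since $(2+\eta)p/(p+1)<2$, we conclude that
\[
u(0)\le C\int_{B_{1/2}}\big(u+|x|^{2-n}u^p\big)\le C .\qedhere
\]
\end{proof}

\end{document}
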